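\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{globalsetting}[theorem]{Global Setting}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\cO}{\mathscr O}
\newcommand{\cJ}{\mathscr J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
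\newcommand{\cZ}{\mathcal Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\title{Tight closure fails to localize in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, without a $\bQ$-Gorenstein hypothesis, the restriction theorem for test ideals can fail along every closed fiber of a family of normal singularities. The same families show that tight closure does not commute with localization, and that it differs from plus closure, in every positive characteristic. Brenner and Monsky proved these two statements in characteristic two. In large characteristic our rings are $F$-rational. The examples come from an explicit line bundle on a family of rational fivefolds, which is big when the parameter is a root of unity and has no multiple with a section otherwise. In particular, bigness of a line bundle is not a constructible condition, even over $\mathbb C$.
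\end{abstract}

\maketitle

\section{Introduction}

Test ideals measure singularities in characteristic $p$, and many of their applications depend on how they behave when a ring is cut by a hypersurface. The basic statement is the \emph{restriction theorem}. All test ideals in this paper are big test ideals.

\begin{theorem*}[{Cf.\ \cite[Theorem 4.1]{HY03}}]
Let $R$ be an $F$-finite domain and $x \in R$. If $R$ and $R/(x)$ are both normal and $\bQ$-Gorenstein, then
\[
  \tau\big(R/(x)\big) \subseteq \tau(R)\cdot R/(x).
\]
\end{theorem*}

Hara and Yoshida derive subadditivity on regular rings from a version of this theorem for pairs. To reach singular rings, Smolkin \cite{Smo18} keeps only those maps on the quotient that lift to $R$. This gives a restriction theorem with no $\bQ$-Gorenstein hypothesis, but with a smaller test ideal on the left. Some such loss is unavoidable for special choices of $x$, because $F$-regularity does not deform \cite{Sin99}. One might still hope that nothing is lost on the general fiber of a family. Our first result rules this out.

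\begin{theoremA}[Theorems \ref{thm:restriction} and \ref{thm:multiplier}]
Let $k$ be an algebraically closed field of characteristic $p>0$. There are a nonzero $g \in k[t]$ and a normal domain $\cR$, finitely generated and flat over $k[t,1/g]$ with normal fibers, such that
\[
  \tau\big(\cR/(t-s)\big) \not\subseteq \tau(\cR)\cdot \cR/(t-s)
\]
for every root of unity $s\in k$ with $g(s)\neq 0$. When $k = \overline{\bF}_p$, this is every closed fiber. In characteristic $0$ the same statement holds for the multiplier ideals of de Fernex and Hacon.
\end{theoremA}

The behavior of general fibers is tied to a much older problem. From the time Hochster and Huneke introduced tight closure \cite{HH90}, a central question was whether it commutes with localization. A related question was whether it agrees with plus closure, as it does for parameter ideals \cite{Smi94}. Brenner and Monsky \cite{BM10} answered both negatively, using a family of plane quartics in characteristic two whose Hilbert--Kunz functions Monsky had computed \cite{Mon98}. That computation is specific to the prime two, and we know of no earlier counterexample in odd characteristic. Our main result covers all primes at once.

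\begin{theoremB}[Theorem \ref{thm:localization} and Corollary \ref{cor:Frational}]
For every prime $p$ there are a normal domain $\cR$ of finite type over $\bF_p$, an ideal $\cI \subseteq \cR$, and a multiplicative set $W\subseteq \cR$ such that
\[
  W^{-1}(\cI^*) \neq (W^{-1}\cI)^* \qquad\text{and}\qquad (W^{-1}\cI)^+ \neq (W^{-1}\cI)^*.
\]
The ring $W^{-1}\cR$ is a graded domain over $\bF_p(t)$ with an isolated singularity. For $p \gg 0$, the ring $\cR$ can be chosen $F$-rational.
\end{theoremB}

Like Brenner and Monsky, we compare the generic fiber of a family with its special fibers. Our approach differs in that the Frobenius map plays no part in making the fibers differ. To any line bundle we attach a cone whose test ideal has an element of degree one exactly when the line bundle is big. We then apply this to the following family.

\begin{theoremC}[Theorem \ref{thm:big}]
Let $g_0 = t\prod_{j=1}^9 (t^j-1)$. There are a smooth projective family $\cZ \to \Spec \bZ[t,1/g_0]$ of rational fivefolds and a line bundle $M$ on $\cZ$ with the following property. Let $s$ be an element of an algebraically closed field with $g_0(s) \neq 0$. If $s$ is a root of unity, then $M_s$ is big. If it is not, then $H^0(Z_s, mM_s) = 0$ for all $m > 0$.
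\end{theoremC}

Over $\mathbb C$, the big locus of this family is countable and Zariski dense. The closest earlier result is Lesieutre's \cite{Les14}. He found an $\mathbb R$-divisor on blowups of $\bP^2$ at ten points that is nef for very general configurations but not for countably many special ones. For Cartier divisors, jumps of bigness were known under reduction modulo $p$; see \cite[Section 4]{CKT24}. We know of no earlier example with a Cartier divisor in a complex family.

We also start from an irrational class on ten-point blowups, and we use Cutkosky's device \cite{Cut86} of projectivizing a split bundle. The new step is to use two copies of the surface, which impose opposite inequalities on the same irrational slope. Cones have been used before to produce non-$\bQ$-Gorenstein pathologies, for instance in \cite{Urb12, Aji26}.

Section 2 collects the facts we need about test ideals and tight closure. Section 3 contains the proof of Theorem C. In Section 4 we relate bigness to tight closure on cones, and in Section 5 we deduce the main statements of Theorems A and B. Section 6 treats multiplier ideals and $F$-rationality. Section 7 lists some questions that our examples leave open.

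\section{Background on test ideals and tight closure}

We refer to \cite{HH90, ST12} for the material on rings and to \cite{Laz04} for the material on divisors.

\begin{globalsetting}
Rings of characteristic $p$ are Noetherian and $F$-finite. The letter $q$ always stands for a power $p^e$, and $F^e_*R$ is $R$ viewed as a module over itself through the $e$-th power of Frobenius.
\end{globalsetting}

\begin{definition}
Let $R$ be a domain of characteristic $p$ and let $I\subseteq R$ be an ideal.
\begin{enumerate}
\item The \emph{test ideal} $\tau(R)$ is the smallest nonzero ideal $J$ with $\varphi(F^e_*J)\subseteq J$ for all $e$ and all $\varphi \in \Hom_R(F^e_*R,R)$.
\item The \emph{tight closure} $I^*$ consists of those $f \in R$ for which there is $c \neq 0$ with $cf^q \in I^{[q]}$ for all $q \gg 0$.
\item The \emph{plus closure} $I^+$ consists of those $f\in R$ that lie in $IR'$ for some module-finite extension domain $R'$.
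\end{enumerate}
\end{definition}

\begin{lemma}[Cf.\ \cite{HH90, Smi94, ST12}]\label{lem:known}
Let $R$ be a domain of characteristic $p$ and let $W\subseteq R\setminus\{0\}$ be a multiplicative set.
\begin{enumerate}
\item We have $W^{-1}\tau(R) = \tau(W^{-1}R)$. If $R_c$ is regular, then a power of $c$ lies in $\tau(R)$.
\item If $c \in \tau(R)$ and $f \in I^*$, then $cf^q \in I^{[q]}$ for all $q \geq 1$. In particular $\tau(R) I^* \subseteq I$.
\item We have $I^+ \subseteq I^*$ and $W^{-1}(I^+) = (W^{-1}I)^+$.
\end{enumerate}
\end{lemma}

Now let $Y$ be a smooth projective variety over an $F$-finite field. For each divisor $L$, the trace of Frobenius is a map
\[
  \Tr\colon F^e_*\cO_Y(K_Y+qL) \to \cO_Y(K_Y+L).
\]
For each divisor $G$, duality for the finite map $F^e$ gives a bijection
\begin{equation}\label{eq:duality}
  H^0(Y, K_Y + qL - G) \xrightarrow{\ \sim\ } \Hom\big(F^e_*\cO_Y(G), \cO_Y(K_Y+L)\big), \qquad \sigma \mapsto \Tr\big(F^e_*(\sigma\cdot -)\big).
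\end{equation}

\begin{lemma}\label{lem:socle}
Suppose that the ground field is algebraically closed. Let $y \in Y$ be a closed point with maximal ideal $\fn = (x_1,\dots,x_{\dim Y})$. Suppose that, in some local trivialization, a section $\sigma$ of $K_Y+qL$ is congruent modulo $\fn^{[q]}$ to a unit times $\prod_i x_i^{q-1}$. Then $\Tr(F^e_*\sigma)$ does not vanish at $y$.
\end{lemma}

\begin{proof}
The hypothesis does not depend on the trivialization, so we use the frame $\bigwedge_i dx_i$ of $K_Y$ and the $q$-th power of a frame of $L$. Then $\Tr$ sends $F^e_*\fn^{[q]}$ into $\fn$ and sends $F^e_*\prod_i x_i^{q-1}$ to $1$. Since $\fn\prod_i x_i^{q-1}\subseteq \fn^{[q]}$, we may replace the unit by its value at $y$, and the claim follows.
\end{proof}

Recall that an $\mathbb R$-divisor is \emph{big} if it is numerically the sum of an ample and an effective $\mathbb R$-divisor. A divisor is big if and only if its pullback by a generically finite surjective projective morphism is big. We also use two standard facts about a smooth projective surface with a nef class $\ell$ such that $\ell^2>0$. A class $c$ with $c^2>0$ and $c\cdot \ell>0$ is big. Moreover, by the Hodge index theorem,
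\begin{equation}\label{eq:hodge}
  c^2\geq 0,\quad c'^2 \geq 0,\quad c\cdot \ell \geq 0,\quad c'\cdot \ell\geq 0 \qquad\Longrightarrow\qquad c\cdot c' \geq 0.
\end{equation}

\section{A line bundle that detects roots of unity}

\begin{setting}\label{set:surface}
Let $D \subseteq \bP^2_{\bZ}$ be the nodal cubic $xyz = x^3-y^3$. Its smooth locus is identified with $\mathbb G_m$ by $\nu(u) = [u:u^2:1-u^3]$. Over $S_0 = \Spec\bZ[t,1/g_0]$, the ten sections
\[
  P_i = \nu(t^{\,i-2}), \qquad 1 \leq i \leq 10,
\]
are disjoint. Let $\Sigma \to S_0$ be the blowup of $\bP^2\times S_0$ along them. We write $\ell$ for the class of a line and $E_i$ for the exceptional divisors. We keep the name $D$ for the strict transform of the cubic.

We fix an algebraically closed field $k$ and a point $s \in S_0(k)$, which we regard as an element of $k^\times$.
\end{setting}

On the fiber $\Sigma_s$ we have $D \sim 3\ell - \sum E_i \sim -K_{\Sigma_s}$ and $D^2=-1$. The group $\operatorname{Pic}^0(D)$ is identified with $k^\times$ by $\sum n_i \nu(u_i)\mapsto \prod u_i^{n_i}$. A line missing the node meets $D$ in three points whose parameters have product $1$. Hence, for a class $c = d\ell - \sum m_iE_i$ with $c\cdot D = 0$,
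\begin{equation}\label{eq:period}
  \cO(c)|_D \cong \cO_D \quad\Longleftrightarrow\quad s^{\sum (i-2)m_i} = 1.
\end{equation}
The points $P_1,P_2,P_3$ are collinear, and the line through them contains no other $P_i$.

\begin{notation}
Set
\[
  \alpha = \ell - E_1-E_2-E_3, \qquad \beta = 7\ell - 3(E_4+\dots+E_{10}).
\]
Let $\theta = (7-\sqrt{21})/2$, and let $\bar\theta$ be its Galois conjugate. Put
\[
  \gamma = \theta - 1 = \frac{5-\sqrt{21}}{2}, \qquad \xi = \theta\alpha+\beta.
\]
Then $\gamma$ is an irrational number in $(0,1)$, and it is a unit of norm $1$ in $\bZ[\theta]$.
\end{notation}

Both $\alpha$ and $\beta$ are orthogonal to $D$. For real numbers $m$ and $u$ we have
\begin{equation}\label{eq:form}
  (m\alpha+u\beta)^2 = -2(m-u\theta)(m-u\bar\theta), \qquad \xi\cdot(m\alpha+u\beta) = \sqrt{21}\,(m-u\theta).
\end{equation}
These identities, and those in \eqref{eq:slopes} below, are checked in Appendix \ref{app}. In particular $\xi^2 = 0$, $\xi\cdot D = 0$ and $\xi\cdot\ell>0$.

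\subsection{The class \texorpdfstring{$\xi$}{xi} on the fibers}

\begin{proposition}\label{prop:nef}
Work in Setting \ref{set:surface}. If $s$ is not a root of unity, then $\xi$ is nef on $\Sigma_s$.
\end{proposition}

\begin{proof}
Let $C$ be an integral curve. If $C^2 \geq 0$, then $\xi\cdot C\geq 0$ by \eqref{eq:hodge}. If $C = D$, then $\xi\cdot C=0$. Otherwise $C^2<0$ and $D\cdot C\geq 0$. By adjunction $C^2 - D\cdot C$ is even and at least $-2$, so $(C^2, D\cdot C)$ is $(-1,1)$ or $(-2,0)$.

In the first case $(C+D)^2 = 0$. Thus $\xi\cdot C = \xi\cdot(C+D)\geq 0$ by \eqref{eq:hodge}.

In the second case $C$ is not one of the $E_i$. So $C \sim d\ell-\sum m_iE_i$ with $d\geq 1$, $m_i \geq 0$ and $\sum m_i = 3d$. Since $C$ misses $D$ and $s$ has infinite order, \eqref{eq:period} gives $\sum (i-2)m_i = 0$. Suppose that $C$ is not the strict transform of the line through $P_1,P_2,P_3$. Then $C\cdot \alpha\geq 0$, which means $m_1+m_2+m_3\leq d$. It follows that
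\[
  \sum (i-2)m_i \geq -m_1 + 2\sum_{i\geq 4} m_i \geq -d+4d>0,
\]
a contradiction. So $C \sim \alpha$, and $\xi\cdot C = \sqrt{21}>0$.
\end{proof}

\begin{proposition}\label{prop:xibig}
Work in Setting \ref{set:surface}. If $s$ is a root of unity, then $\xi$ is big on $\Sigma_s$.
\end{proposition}

\begin{proof}
Let $N$ be the order of $s$. As $\gamma$ is a unit, there is $j \geq 1$ with $\gamma^j \equiv 1$ modulo $N\bZ[\theta]$. Write
\[
  -\gamma^j = m - u\theta, \qquad m,u\in\bZ.
\]
Then $N$ divides $u$. Conjugating gives $-\gamma^{-j} = m-u\bar\theta$. Therefore $u\sqrt{21} = \gamma^{-j}-\gamma^j>0$, and $m = u\theta-\gamma^j>0$. By \eqref{eq:form}, the class $c = m\alpha+u\beta$ satisfies
\[
  c^2 = -2, \qquad c\cdot D = 0, \qquad c\cdot\ell>0, \qquad \xi\cdot c = -\sqrt{21}\,\gamma^j<0.
\]

We claim that $c$ is effective. The exponent in \eqref{eq:period} is $105u$ for this class, so $\cO(c)|_D\cong\cO_D$. By Serre duality $h^2(c-D) = h^0(-c) = 0$. Thus $H^1(\Sigma_s,c)$ surjects onto $H^1(D,\cO_D) = k$. We also have $h^2(c) = h^0(-D-c) = 0$, and Riemann--Roch gives $\chi(c) = 0$. So $h^0(c) = h^1(c)\geq 1$, as claimed.

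For small $\varepsilon>0$ we have $(\xi-\varepsilon c)^2 = -2\varepsilon\,\xi\cdot c - 2\varepsilon^2>0$ and $(\xi-\varepsilon c)\cdot\ell>0$. Hence $\xi-\varepsilon c$ is big, and so is $\xi = (\xi-\varepsilon c)+\varepsilon c$.
\end{proof}

\subsection{From a real class to a line bundle}

For $x\in\mathbb R$, define
\[
  B_x = (1+x)\alpha+\beta, \qquad B'_x = 7(1-x)\alpha+(5-2x)\beta.
\]
These two segments cross the ray through $\xi$ at the same time and in opposite directions:
\begin{equation}\label{eq:slopes}
  B_\gamma = \xi,\qquad B'_\gamma = \sqrt{21}\,\xi, \qquad \xi\cdot B_x = \sqrt{21}\,(x-\gamma), \qquad \xi\cdot B'_x = 21(\gamma-x).
\end{equation}
On $\Sigma\times_{S_0}\Sigma$, put $N_x = \operatorname{pr}_1^*B_x + \operatorname{pr}_2^*B'_x$. The classes $N_0$ and $N_1$ are integral. We define
\[
  \rho\colon \cZ = \bP\big(\cO(N_0)\oplus\cO(N_1)\big) \to \Sigma\times_{S_0}\Sigma, \qquad M = \cO_{\cZ}(1),
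\]
using the convention that $\rho_*M = \cO(N_0)\oplus\cO(N_1)$.

\begin{theorem}\label{thm:big}
Work in Setting \ref{set:surface}. If $s$ is a root of unity, then $M_s$ is big. Otherwise $H^0(Z_s,mM_s)=0$ for all $m>0$.
\end{theorem}

\begin{proof}
Suppose that $s$ is not a root of unity. By the K\"unneth formula,
\[
  H^0(Z_s,mM_s) = \bigoplus_{i=0}^m H^0(\Sigma_s, mB_{i/m})\otimes H^0(\Sigma_s, mB'_{i/m}).
\]
The class $\xi$ is nef by Proposition \ref{prop:nef}. By \eqref{eq:slopes}, the first factor of a summand vanishes unless $i/m\geq\gamma$, and the second vanishes unless $i/m\leq\gamma$. As $\gamma$ is irrational, every summand is zero.

Now suppose that $s$ is a root of unity. Then $N_\gamma$ is big, by \eqref{eq:slopes} and Proposition \ref{prop:xibig}. The divisors $M_s-\rho^*N_0$ and $M_s - \rho^*N_1$ are effective, and hence so is their convex combination $M_s-\rho^*N_\gamma$. Choose a divisor $G$ on $\Sigma_s\times\Sigma_s$ such that $M_s+\rho^*G$ is ample. Choose $\varepsilon>0$ such that $N_\gamma-\varepsilon G$ is big. Then
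\[
  (1+\varepsilon)M_s = \varepsilon(M_s+\rho^*G) + (M_s-\rho^*N_\gamma)+\rho^*(N_\gamma-\varepsilon G)
\]
is numerically the sum of an ample and an effective $\mathbb R$-divisor.
\end{proof}

\begin{example}
Take $t=2$. We obtain a line bundle on a rational fivefold over $\bQ$, no positive multiple of which has a section. Its reduction modulo $p$ is big for every prime $p\notin\{2,3,5,7,17,31,73,127\}$.
\end{example}

\begin{example}\label{ex:anticanonical}
The anticanonical bundle can behave in the same way. Let
\[
  Z'_s = \bP\big(\cO\oplus\cO(N_0)\oplus\cO(N_1)\big) \to \Sigma_s\times\Sigma_s,
\]
and put $D_2 = \operatorname{pr}_1^*D+\operatorname{pr}_2^*D$. Then
\[
  H^0(Z'_s,-mK_{Z'_s}) = \bigoplus_{i,j\geq -m,\ i+j\leq m} H^0\big(\Sigma_s\times \Sigma_s,\ iN_0+jN_1+mD_2\big).
\]
If $s$ is not a root of unity, then intersecting with $\xi$ on both factors shows that a nonzero summand has $j = (i+j)\gamma$. So $i=j=0$. Since $D$ is integral and $D^2<0$, we get $h^0(-mK_{Z'_s}) = 1$ for all $m \geq 0$.

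If $s$ is a root of unity, then $\cO(1)$ is big, by the last argument in the proof of Theorem \ref{thm:big}. So $-K_{Z'_s}$ is big, being the sum of $\cO(1)$ and the effective divisors $\cO(1)-N_0$, $\cO(1)-N_1$ and $D_2$.
\end{example}

\section{Test ideals and tight closure on cones}

\begin{setting}\label{set:cone}
$Y$ is a smooth, geometrically connected, projective variety of positive dimension over a field $\bK$, and $H$ is a very ample divisor on $Y$. We set
\[
  R = \bigoplus_{m\geq 0}H^0(Y,mH), \qquad L = H-K_Y.
\]
\end{setting}

The ring $R$ is a normal domain, and $R_c$ is regular for every nonzero $c\in R_1$.

\subsection{Tight closure when \texorpdfstring{$L$}{L} is not big}

\begin{notation}
Let $\lambda\colon R_b\to \bK$ be a nonzero linear functional, extended by zero to the other degrees of $R$. We write
\[
  I_\lambda = \{f\in R \mid \lambda(fR) = 0\}.
\]
This is a homogeneous ideal containing $R_{>b}$, and $(f,f')\mapsto\lambda(ff')$ is a perfect pairing on $R/I_\lambda$. We call $\lambda$ \emph{deep} if $I_\lambda$ has no nonzero element of degree at most $\dim Y+2$.
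\end{notation}

\begin{lemma}\label{lem:deep}
Work in Setting \ref{set:cone}. If the $\bK$-rational points of $Y$ are dense, then a deep functional exists.
\end{lemma}

\begin{proof}
Choose distinct rational points $y_1,\dots,y_a$, and trivialize $H$ at each of them. We may arrange that the evaluation map $R_j\to\bK^a$ is injective for all $j\leq \dim Y+2$. Take $b$ so large that $R_{b-j}\to\bK^a$ is surjective for these $j$, and set $\lambda(f) = \sum_i f(y_i)$ for $f \in R_b$.

Let $0\neq f\in R_j$ with $j \leq \dim Y+2$. Then $f(y_i)\neq 0$ for some $i$. There is $f'\in R_{b-j}$ that is nonzero at $y_i$ and vanishes at the other points, and then $\lambda(ff')\neq 0$.
\end{proof}

The lifting step in the next proof adapts the degree argument of Lyubeznik and Smith \cite{LS99}.

\begin{proposition}\label{prop:tight}
Work in Setting \ref{set:cone}, with $\bK$ an $F$-finite field of characteristic $p$. Suppose that $L$ is not big, and let $\lambda\colon R_b\to\bK$ be deep. Then $R_{b-1}\subseteq I_\lambda^*$.
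\end{proposition}

\begin{proof}
Write $I = I_\lambda$. Fix $d>0$ such that $dH-K_Y$ is ample and $H^i(Y,mH) = 0$ for all $i>0$ and $m\geq d$. Fix a nonzero $c\in R_d$. We show that $cf^q\in I^{[q]}$ for all $f\in R_{b-1}$ and all $q$. Suppose that this fails for some $f$ and $q$.

Let $\mathscr F = F^e_*\cO_Y(dH)$, and consider the graded $R$-module
\[
  Q = \bigoplus_{j\in\bZ}H^0(Y,\mathscr F(jH)), \qquad Q_j = R_{d+qj}.
\]
The action is $a\cdot x = a^qx$. Thus $c\in Q_0$, and our assumption says that $f\cdot c\in Q_{b-1}$ is not in $IQ$. Choose a $\bK$-linear functional $\mu$ on $Q_{b-1}$ that kills $(IQ)_{b-1}$ and has $\mu(f\cdot c)\neq 0$. Extend it by zero to the other degrees. Because $\lambda$ defines a perfect pairing on $R/I$, there is a unique map $\bar\varphi\colon Q\to R/I$ with
\[
  \lambda\big(a\,\bar\varphi(x)\big) = \mu(a\cdot x) \qquad\text{for all } a\in R,\ x\in Q.
\]
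This map is $R$-linear, it raises degrees by one, and $\bar\varphi(c)\neq 0$.

Next we lift $\bar\varphi$ to $R$. By the choice of $d$, we have $H^i(Y,\mathscr F(jH)) = 0$ for all $i>0$ and $j\geq 0$. So $Q$ has Castelnuovo--Mumford regularity at most $\dim Y$ over the polynomial ring $\Sym_{\bK} R_1$. In particular it has homogeneous generators whose relations are generated in degrees at most $\dim Y+1$. Lift the images of these generators to homogeneous elements of $R$. Each generating relation is then sent to an element of $I$ of degree at most $\dim Y+2$, and such an element is zero because $\lambda$ is deep. We obtain a graded $(\Sym_{\bK} R_1)$-linear map $\varphi\colon Q\to R(1)$ with $\varphi(c)\neq 0$.

Since $H$ is very ample, $\varphi$ sheafifies to a nonzero map $F^e_*\cO_Y(dH)\to\cO_Y(H)$. By \eqref{eq:duality}, the divisor $qL-(dH-K_Y)$ has a nonzero section. As $dH-K_Y$ is ample, $L$ is big. This is a contradiction.
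\end{proof}

\begin{corollary}\label{cor:tausmall}
In the situation of Proposition \ref{prop:tight}, we have $\tau(R)\subseteq R_{\geq 2}$.
\end{corollary}

\begin{proof}
Let $c\in\tau(R)$, and let $c_0$ and $c_1$ be its components of degrees $0$ and $1$. By Lemma \ref{lem:known}(2), $cR_{b-1}\subseteq I_\lambda$. As $I_\lambda$ is homogeneous, it contains $c_0R_{b-1}$ and $c_1R_{b-1}$. The second containment means that $c_1\in I_\lambda$, so $c_1=0$. The pairing between $R_1$ and $R_{b-1}$ is nonzero, so $R_{b-1}\not\subseteq I_\lambda$. Hence $c_0=0$.
\end{proof}

\subsection{Test elements when \texorpdfstring{$L$}{L} is big}

Bigness of $L$ alone does not guarantee that $\tau(R)$ meets $R_1$; the space $R_1$ has to receive a nonzero Frobenius trace. The following construction guarantees this, however small the volume of the line bundle we start from.

\begin{setting}\label{set:universal}
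$Z$ is a smooth, geometrically connected, projective variety of dimension $n\geq 1$ over a field $\bK$. We are given a divisor $M$ and a very ample divisor $A$ on $Z$. We fix $N\geq n+1$ such that $NA+M$, $K_Z+NA+M$ and $K_Z+NA+2M$ are very ample.

Let $V = H^0(Z, NA)\otimes H^0(\bP^1,\cO(3))$, and let $\bP^r$ be the space of lines in $V$. Let
\[
  Y\subseteq Z\times\bP^1\times\bP^r
\]
be the universal divisor. Write $h_1$ and $h_2$ for the hyperplane classes of $\bP^1$ and $\bP^r$. We omit pullbacks from the notation, and we put
\[
  H = (K_Z+NA+M)+h_1+h_2.
\]
\end{setting}

Since $V$ is base point free, $Y$ is a projective bundle over $Z\times\bP^1$. So we are in Setting \ref{set:cone}. The class of $Y$ is $NA+3h_1+h_2$, and adjunction gives
\begin{equation}\label{eq:L}
  K_Y = K_Z+NA+h_1-rh_2, \qquad L = M+(r+1)h_2.
\end{equation}
The projection $\pi\colon Y\to Z\times\bP^r$ is surjective and generically finite, and $L$ is pulled back along it. Therefore \emph{$L$ is big if and only if $M$ is big}.

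The next proof produces a section by concentrating the trace at one point, in the manner of \cite{Sch14}.

\begin{proposition}\label{prop:testelement}
Work in Setting \ref{set:universal}, with $\bK$ algebraically closed of characteristic $p$. If $M$ is big, then $\tau(R)$ contains a nonzero element of degree one.
\end{proposition}

\begin{proof}
We first choose a point of $Y$. Write $mM\sim A+G$ with $m>0$ and $G$ effective, and pick a closed point $z\in Z$ outside $G$. Choose $s_0,\dots,s_n\in H^0(Z,A)$ such that $s_0(z)\neq 0$ and the functions $x_i = s_i/s_0$, $1 \le i \le n$, are local parameters at $z$. Let $[u:v]$ be coordinates on $\bP^1$, and consider the elements
\[
  \delta_0 = uv\,\big(s_0^Nu+s_0^{N-n}s_1\cdots s_n\,v\big), \qquad \delta_1 = s_0^Nv^3
\]
of $V$. Extend them to a basis $\delta_0,\dots,\delta_r$, with dual coordinates $l_0,\dots,l_r$ on $\bP^r$. Then $Y$ is defined by $\sum l_i\delta_i = 0$, and it contains the point
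\[
  y = \big(z,\ [0:1],\ [1:0:\dots:0]\big).
\]
The restriction of $\delta_0$ to $\{z\}\times\bP^1$ is a nonzero multiple of $u^2v$. So the fiber of $\pi$ through $y$ is finite, and $\pi$ is finite over a neighborhood of $\pi(y)$.

Near $y$ we dehomogenize by setting $s_0 = v = l_0 = 1$. The equation of $Y$ becomes
\[
  l_1 = -u(u+x_1\cdots x_n)-\sum_{i\geq 2}l_i\delta_i.
\]
Thus the maximal ideal of $\cO_{Y,y}$ is $\fn = (x_1,\dots,x_n,u,l_2,\dots,l_r)$. Working modulo $l_2^q,\dots,l_r^q$ and then modulo $u^q$, we find
\begin{equation}\label{eq:corner}
  (l_1\cdots l_r)^{q-1}\equiv \pm\,(x_1\cdots x_n\,u\,l_2\cdots l_r)^{q-1} \pmod{\fn^{[q]}}.
\end{equation}

By Lemma \ref{lem:known}(1), a power of any element of $R_1$ lies in $\tau(R)$. So there are $d>0$ and $c\in\tau(R)\cap R_d$ with $c(y)\neq 0$. Put $J = K_Y-dH+rh_2$. We claim that, for $q\gg0$, the divisor $J+q(M+h_2)$ has a section $\sigma'$ with $\sigma'(y)\neq 0$. Write $q = am+i$ with $0\leq i<m$. Then
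\[
  J+q(M+h_2)\sim \big(J+iM+a(A+h_2)\big)+(q-a)h_2+aG.
\]
The last two terms have sections that do not vanish at $y$. For the first term, let $\mathscr G = \cO_Y(J+iM)$. The map $\pi^*\pi_*\mathscr G\to\mathscr G$ is surjective at $y$, because $\pi$ is finite near $\pi(y)$. Also $A+h_2$ is ample on $Z\times\bP^r$, so the twist of $\pi_*\mathscr G$ by $a(A+h_2)$ is globally generated for $a\gg0$. There are only finitely many $i$, so the claim follows.

Fix such a $q$. By \eqref{eq:L}, the product $\sigma = (l_1\cdots l_r)^{q-1}\sigma'$ is a section of $K_Y+qL-dH$. Through \eqref{eq:duality} it defines a map $\psi\colon F^e_*\cO_Y(dH)\to\cO_Y(H)$. By \eqref{eq:corner} and Lemma \ref{lem:socle}, the element
\[
  \psi(F^e_*c) = \Tr(F^e_*(\sigma c))\in R_1
\]
does not vanish at $y$.

Finally, twisting $\psi$ and taking global sections gives an $R$-linear map from the direct summand $\bigoplus_j R_{d+qj}$ of $F^e_*R$ to $R$. Extend it by zero to $F^e_*R$. Since $c\in\tau(R)$, the definition of the test ideal gives $\psi(F^e_*c)\in\tau(R)$.
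\end{proof}

\section{Failure of restriction and of localization}

We now carry out the construction of Setting \ref{set:universal} in the family of Theorem \ref{thm:big}.

\begin{setting}\label{set:family}
Let $k$ be a perfect field of any characteristic. Let $T = k[t,1/g]$, where $g$ is a nonzero multiple of $g_0$, and put $S = \Spec T$. We write $(\cZ,M)$ for the base change to $S$ of the family in Section 3.

Choose a relatively very ample divisor $A$ on $\cZ$. Choose $N\geq 6$ such that the three divisors listed in Setting \ref{set:universal} are relatively very ample. After enlarging $g$, the $T$-modules $H^i(\cZ,NA)$ are free. We may then form the universal divisor $\cY\to S$ and the divisor $H$ on it, and we set
\[
  \cR = \bigoplus_{m\geq0}H^0(\cY,mH).
\]
By Serre vanishing, only finitely many of the modules $H^i(\cY,mH)$ with $i>0$ and $m \geq 0$ are nonzero. So after enlarging $g$ again, all the $H^i(\cY,mH)$ with $i, m \geq 0$ are free, and their formation commutes with base change.

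Let $W = T\setminus\{0\}$ and $R_\eta = W^{-1}\cR$. For $s\in S(\bar k)$, let $R_s = \cR\otimes_T\bar k$.
\end{setting}

The ring $\cR$ is a normal domain of finite type over $k$. The rings $R_\eta$ and $R_s$ are the cones that Setting \ref{set:universal} attaches to the corresponding fibers of $(\cZ, M)$.

The generic fiber $Y_\eta$ is a rational variety over the infinite field $k(t)$, so its rational points are dense. Since $t\in k(t)$ is not a root of unity, Theorem \ref{thm:big} shows that $L$ is not big on $Y_\eta$. On the other hand, $S(\bar k)$ contains infinitely many roots of unity $s$, and $M_s$ is big for each of them.

\begin{theorem}\label{thm:restriction}
Work in Setting \ref{set:family}, with $k$ algebraically closed of characteristic $p$. Then $\tau(R_s)\not\subseteq\tau(\cR)R_s$ for every root of unity $s\in S(k)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:known}(1), Lemma \ref{lem:deep} and Corollary \ref{cor:tausmall}, we have
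\[
  \tau(\cR)\subseteq\tau(R_\eta)\cap\cR\subseteq\cR_{\geq2}.
\]
By Proposition \ref{prop:testelement}, $\tau(R_s)$ contains a nonzero element of degree one.
\end{proof}

\begin{theorem}\label{thm:localization}
Work in Setting \ref{set:family}, with $k$ of characteristic $p$. Let $\lambda\colon (R_\eta)_b\to k(t)$ be a deep functional, and let $\cI = I_\lambda\cap\cR$. Then
\[
  \cR_{b-1}\subseteq (W^{-1}\cI)^* \qquad\text{and}\qquad \cR_{b-1}\not\subseteq W^{-1}(\cI^*).
\]
Consequently $W^{-1}(\cI^*)\neq(W^{-1}\cI)^*$ and $(W^{-1}\cI)^+\neq(W^{-1}\cI)^*$.
\end{theorem}

\begin{proof}
We have $W^{-1}\cI = I_\lambda$, so the first containment is Proposition \ref{prop:tight}.

Suppose that $\cR_{b-1}\subseteq W^{-1}(\cI^*)$. As $\cR_{b-1}$ is a finite $T$-module, there is $w\in W$ with $w\cR_{b-1}\subseteq\cI^*$. Rescale $\lambda$ so that it maps $\cR_b$ into $T$. Since $\lambda$ is deep, the induced map of finite free $T$-modules
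\[
  \cR_1\to\Hom_T(\cR_{b-1},T), \qquad c\mapsto\lambda(c\cdot-),
\]
is injective. It therefore remains injective at all but finitely many points of $S(\bar k)$. Choose a root of unity $s\in S(\bar k)$ at which it is injective and at which $w(s)\neq0$. Let $\lambda_s\colon (R_s)_b\to\bar k$ be the specialization of $\lambda$. It vanishes on the degree $b$ part of the homogeneous ideal $\cI R_s$.

We claim that $(R_s)_{b-1}\subseteq(\cI R_s)^*$. Pick $a\in\cR_1$ with nonzero image in the domain $R_s$. The ring $\cR_a$ is regular, so $a^m\in\tau(\cR)$ for some $m$. For $f\in\cR_{b-1}$, Lemma \ref{lem:known}(2) gives $a^m(wf)^q\in\cI^{[q]}$ for all $q$. Mapping these relations to $R_s$, where $w$ is a unit, proves the claim.

By Proposition \ref{prop:testelement}, there is a nonzero $c\in\tau(R_s)$ of degree one. The claim and Lemma \ref{lem:known}(2) give $c\,(R_s)_{b-1}\subseteq\cI R_s$. Hence $\lambda_s(c\cdot-) = 0$, contrary to the choice of $s$.

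For the statement on plus closure, Lemma \ref{lem:known}(3) gives
\[
  (W^{-1}\cI)^+ = W^{-1}(\cI^+)\subseteq W^{-1}(\cI^*) \subsetneq (W^{-1}\cI)^*. \qedhere
\]
\end{proof}

\section{Comparison with multiplier ideals}

Let $X$ be a normal variety over an algebraically closed field of characteristic $0$. Following \cite[Theorem 1.1]{dFH09}, its multiplier ideal is
\[
  \cJ(X) = \sum_\Delta\cJ(X,\Delta),
\]
where $\Delta$ runs over the effective $\bQ$-divisors such that $K_X+\Delta$ is $\bQ$-Cartier.

In Setting \ref{set:cone}, the cone $X=\Spec R$ is resolved by the total space $\mu\colon U\to X$ of $\cO_Y(-H)$. The exceptional divisor is the zero section $Y$, and $R_{\geq m}$ is the ideal of functions vanishing to order at least $m$ along it. Given $\Delta$ as above, write
\[
  \mu^*(K_X+\Delta) = K_U+\Delta_U+aY,
\]
where $\Delta_U$ is the strict transform. Restrict this to $Y$, using $Y|_Y \sim -H$ and $K_U|_Y \sim K_Y+H = 2H-L$. We get
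\begin{equation}\label{eq:coefficient}
  L\sim_{\bQ}(2-a)H+\Delta_U|_Y.
\end{equation}
The same discussion applies over $S$ to $\cX = \Spec\cR$, with \eqref{eq:coefficient} holding on the generic fiber of $\cY$.

\begin{theorem}\label{thm:multiplier}
Work in Setting \ref{set:family}, with $k$ algebraically closed of characteristic $0$. Let $X_s = \Spec R_s$. Then $\cJ(X_s)\not\subseteq\cJ(\cX)R_s$ for every root of unity $s\in S(k)$.
\end{theorem}

\begin{proof}
As $L$ is not big on $Y_\eta$, equation \eqref{eq:coefficient} forces $a\geq2$ for every $\Delta$ on $\cX$. Elements of $\cJ(\cX,\Delta)$ vanish to order at least $\lfloor a\rfloor$ along $\cY$. So $\cJ(\cX)\subseteq\cR_{\geq2}$.

It remains to find a nonzero element of degree one in $\cJ(X_s)$. We drop $s$ from the notation. Since $M$ is big, there is an effective $\Gamma_Z\sim_{\bQ}M$. As $N\geq \dim Z+1$, Nadel vanishing and Castelnuovo--Mumford regularity show that
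\[
  \cO_Z(K_Z+NA+M)\otimes\cJ(Z,\Gamma_Z)
\]
is globally generated \cite[Proposition 9.4.26]{Laz04}.

Let $\Gamma_1\sim_{\bQ}L$ be the pullback of $\Gamma_Z$ to $Y$, plus one half of a general member of $|2(r+1)h_2|$. The map $Y\to Z$ is smooth and this linear system is free, so $\cJ(Y,\Gamma_1) = \cJ(Z,\Gamma_Z)\cO_Y$. Take a nonzero section of the sheaf displayed above, and multiply it by nonzero sections of $h_1$ and $h_2$. This gives
\[
  0\neq c\in H^0\big(Y,\cO_Y(H)\otimes\cJ(Y,\Gamma_1)\big).
\]

Since $L$ is big, we can write $L\sim_{\bQ}\varepsilon H+\Gamma_2$ with $0<\varepsilon<1$ rational and $\Gamma_2$ effective. For a small rational $\delta>0$, put $\Gamma = (1-\delta)\Gamma_1+\delta\Gamma_2$. Then
\[
  \cJ(Y,\Gamma)\supseteq\cJ(Y,\Gamma_1+\delta\Gamma_2) = \cJ(Y,\Gamma_1), \qquad K_Y+\Gamma\sim_{\bQ}(1-\delta\varepsilon)H.
\]
Let $\Delta$ be the cone over $\Gamma$. The second relation implies that $K_X+\Delta$ is $\bQ$-Cartier \cite[Proposition 3.14]{Kol13}, and \eqref{eq:coefficient} gives $a = 2-\delta\varepsilon$. So $\lfloor a\rfloor = 1$.

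A log resolution of $(Y,\Gamma)$ pulls back, along the projection $U \to Y$, to a log resolution of $(U,\Delta_U+Y)$. Hence
\[
  \cJ(X,\Delta) = \mu_*\big(\cJ(Y,\Gamma)\cdot\cO_U(-Y)\big) = \bigoplus_{m\geq1}H^0\big(Y,\cO_Y(mH)\otimes\cJ(Y,\Gamma)\big).
\]
This ideal contains $c$.
\end{proof}

Characteristic $0$ also tells us that the singularities in our examples are mild.

\begin{proposition}\label{prop:rational}
Work in Setting \ref{set:family}, with $k$ of characteristic $0$. Then $\cR$ has rational singularities.
\end{proposition}

\begin{proof}
The higher cohomology of the structure sheaf of the resolution above is $\bigoplus_{m\geq0}H^i(\cY,mH)$, $i>0$. These modules are free over $T$, so it suffices to show that $H^i(Y,mH) = 0$ for $i>0$ and $m\geq0$ on a geometric fiber $Y$.

For $m=0$ this holds because $Y$ is smooth and rational. For $m\geq2$ it follows from Kodaira vanishing. Indeed $mH-K_Y = (m-2)H+(H+L)$, and
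\[
  H+L = (K_Z+NA+2M)+h_1+(r+2)h_2
\]
is ample.

For $m=1$, we work on $Z\times\bP^1\times\bP^r$. There $H$ has no higher cohomology, by the K\"unneth formula and Kodaira vanishing on $Z$. We also have $H-Y\sim(K_Z+M)-2h_1$. The divisor $K_Z+M$ has degree $-1$ on the fibers of the $\bP^1$-bundle $\rho$, so it has no cohomology at all. Hence neither does $H-Y$. The restriction sequence for $Y$ finishes the proof.
\end{proof}

\begin{corollary}\label{cor:Frational}
For $p\gg0$ and $k = \bF_p$, the ring $\cR$ in Theorem \ref{thm:localization} can be chosen $F$-rational.
\end{corollary}

\begin{proof}
Make the choices in Setting \ref{set:family} over $\bQ$. They spread out over a localization $\bZ[1/m]$, and for $p\gg0$ they reduce to an instance of Setting \ref{set:family} over $\bF_p$. By the theorem of Hara and of Mehta--Srinivas \cite{Har98, MS97}, a variety with rational singularities has $F$-rational reductions for $p\gg0$. Now apply Proposition \ref{prop:rational}.
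\end{proof}

\section{Further questions}

Our rings have dimension $r+7$, where $r$ comes from a complete linear system and is large. We have made no attempt to reduce it. The example of Brenner and Monsky is a three-dimensional hypersurface, and our method does not reach that case.

\begin{question}
Does tight closure fail to localize in some three-dimensional ring, or in some hypersurface ring, for every odd $p$?
\end{question}

Theorem C concerns bigness only. The line bundles there are not nef on the generic fiber, and we do not know how to obtain the analogous statement for nefness.

\begin{question}
Is there a line bundle on a complex projective family whose nef locus is nonempty and not Zariski open?
\end{question}

Finally, Schwede and Smith \cite{SS10} asked whether varieties of globally $F$-regular type are log Fano. Example \ref{ex:anticanonical}, with $t=2$, gives a smooth rational variety whose anticanonical bundle is not big, although it is big modulo every large prime. This does not answer their question, because the reductions map onto surfaces whose anticanonical bundle is not big. It does show that a positive answer must use more about the reductions than the bigness of $-K$.

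\appendix

\section{Intersection computations}\label{app}

Here we verify the numerical statements of Section 3. From $\ell^2=1$ and $E_i^2=-1$ we get
\[
  \alpha^2=-2,\qquad \alpha\cdot\beta = 7,\qquad \beta^2 = -14,\qquad \alpha\cdot D = \beta\cdot D = 0.
\]
The numbers $\theta$ and $\bar\theta$ are the roots of $X^2-7X+7$. Thus
\[
  (m\alpha+u\beta)^2 = -2(m^2-7mu+7u^2) = -2(m-u\theta)(m-u\bar\theta).
\]
Next, $7-2\theta = \sqrt{21}$ and $7\theta-14 = -\sqrt{21}\,\theta$. Therefore
\[
  \xi\cdot(m\alpha+u\beta) = (7-2\theta)m+(7\theta-14)u = \sqrt{21}\,(m-u\theta),
\]
which proves \eqref{eq:form}. For the class $m\alpha+u\beta$, the exponent in \eqref{eq:period} is
\[
  m(-1+0+1)+3u(2+3+\dots+8) = 105u.
\]

For \eqref{eq:slopes}, we have $1+\gamma = \theta$, $\ 5-2\gamma = \sqrt{21}$ and $7(1-\gamma) = \sqrt{21}\,\theta$. These give $B_\gamma = \xi$ and $B'_\gamma = \sqrt{21}\,\xi$. So the affine functions $\xi\cdot B_x$ and $\xi\cdot B'_x$ both vanish at $x=\gamma$. By \eqref{eq:form}, their slopes are $\xi\cdot\alpha = \sqrt{21}$ and
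\[
  \xi\cdot(-7\alpha-2\beta) = \sqrt{21}\,(2\theta-7) = -21.
\]

\end{document}
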